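\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hh}{\mathbb H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\id}{\operatorname{id}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\eps}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Centralisers of nonlinearizable germs and the\\ optimal condition for simultaneous linearization}
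\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $d$ we determine the vectors $(\alpha_1,\dots,\alpha_d)$ such that all commuting holomorphic germs of $(\C,0)$ with these rotation numbers are simultaneously linearizable. Equivalently, we determine which finitely generated groups of rotation numbers occur in centralisers of nonlinearizable germs. The criterion is purely arithmetic and is defined by recursion on the rank. It involves double logarithms of small divisors, both for the group generated by the rotation numbers and for the kernels of its resonances. For two independent rotation numbers it reduces to a single series of P\'erez Marco type. We show by an example that this series does not decide the question for any $d\ge3$.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Commuting germs}
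Let $f(z)=e^{2\pi i\alpha}z+O(z^2)$ be a holomorphic germ with $\alpha$ irrational. An invertible germ commuting with $f$ is determined by its multiplier, and is linear in any coordinate that linearizes $f$. If $f$ is not linearizable, these multipliers have modulus one, and the rotation numbers of the centraliser form a group $\mathcal G(f)\subset\R/\Z$.

Si~\cite{Si} proved that $\mathcal G(f)$ is generated by $\alpha$ when $f$ is a quadratic polynomial. For other germs it can be uncountable~\cite{PM95}, but Moser~\cite{Moser} showed that it obeys joint arithmetic restrictions. Avila, Cheraghi and Eliad~\cite{ACE} record its optimal size as an open problem. We solve this problem for finitely generated subgroups, by finding the optimal arithmetic condition for simultaneous linearization.

Given real numbers $\alpha_1,\dots,\alpha_d$, put
\[
 \Lambda=\Z+\Z\alpha_1+\dots+\Z\alpha_d\subset\R .
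\]
If $\Lambda$ has rank two, then $\Lambda=\frac1m\Z+\Z\theta$, and nonlinearizable commuting germs with these rotation numbers exist exactly when $\theta$ is not a Brjuno number. One direction is Brjuno's theorem~\cite{Brjuno}. For the other, take a nonlinearizable germ $F$ with rotation number $m\theta$ from Yoccoz's theorem~\cite{Yoccoz}, and use $F(z^m)^{1/m}$ and the rotation of order $m$. From now on $\Lambda$ has rank $r\ge3$.

Fix a basis of $\Lambda$. The \emph{height} $\hgt(t)$ of $t\in\Lambda$ is the largest modulus of its coordinates. For a nonzero subgroup $K$, let $\hgt(K)$ be the least $H$ such that $K$ has a basis of elements of height at most $H$. Put
\[
 \nu(K)=\inf_{t\in K\setminus\{0\}}\frac{\hgt(t)}{|t|},\qquad
 \cE(x)=\exp\exp\sqrt x .
\]
Thus $\nu(K)$ is large when $K$ is generated by very small numbers.

A real number $\xi\ge\hgt(K)$ is a \emph{resonance} of a subgroup $K$ of rank at least two if there is a surjective homomorphism $P:K\to\Z$ with
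\[
 |P(t)-\xi t|\le\hgt(t)/\cE(\xi)\qquad(t\in K).
\]
The homomorphism is unique, and we write $K_\xi=\ker P$. We say that $K$ is \emph{awake} at $b>0$ if $\nu(K)\le b^2$, and \emph{asleep} otherwise. For a discrete set $S\subset[1,\infty)$, the \emph{deadline} $b(K,S)$ is the least $b\in S$ at which $K$ is awake, or $\infty$ if there is none.

\begin{definition}\label{def:main}
If $K$ has rank at most two, put $\cB(K,S)=\infty$. If $K$ has larger rank, an \emph{$S$-chain} of $K$ is a finite or infinite sequence of resonances $\xi_i$ of $K$, with $\xi_{i+1}>2\xi_i$, together with \emph{gains} $\ell_i\ge0$, such that
\begin{equation}\label{eq:chain}
 e^{\xi_i\ell_i}\le\log\nu(K_{\xi_i}),\qquad
 e^{\xi_i\ell_i}\le\cB\bigl(A,\,S\cup\{\xi_1,\xi_2,\dots\}\bigr).
\end{equation}
The second inequality is required for $A=K_{\xi_i}$ and for every nonzero subgroup $A\subset K_{\xi_i}$ with $\hgt(A)\le\xi_i$. Let $\cB(K,S)$ be the supremum of $\sum\ell_i$ over the $S$-chains of $K$ with all $\xi_i\le2b(K,S)$.

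We call $\Lambda$ \emph{flexible} if it has an $\varnothing$-chain with $\sum\ell_i=\infty$.
\end{definition}

The definition has the following meaning. A resonance $\xi$ can shrink the domain of linearization by a factor of about $e^{-\ell}$. Doing so forces the kernel $K_\xi$ to act on a domain whose modulus is exponential in $\xi\ell$. The resonances of the kernel must use up that modulus before the larger group can profit from a new resonance.

\begin{theorem}[The optimal condition]\label{thm:main}
Suppose that $\Lambda$ has rank at least three. There exist commuting germs $f_j(z)=e^{2\pi i\alpha_j}z+O(z^2)$, $1\le j\le d$, which are not simultaneously linearizable if and only if $\Lambda$ is flexible.
\end{theorem}

In other words, $\Lambda/\Z\subset\mathcal G(f)$ for some nonlinearizable $f$ exactly when $\Lambda$ is flexible. In particular flexibility does not depend on the basis. To state some explicit consequences, let $\|q\alpha\|=\max_j\operatorname{dist}(q\alpha_j,\Z)$ and
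\[
 \Omega(N)=\max_{1\le q\le N}\|q\alpha\|^{-1},\qquad
 \mathcal P(\alpha)=\sum_{n\ge0}2^{-n}\log\log\Omega(2^n).
\]

\begin{corollary}\label{cor:explicit}
Suppose that $\Lambda$ has rank $r\ge3$.
\begin{enumerate}
\item[(a)] If $\mathcal P(\alpha)<\infty$, all commuting germs with rotation numbers $\alpha_j$ are simultaneously linearizable. The converse holds for $r=3$.
\item[(b)] If $\limsup_{q\to\infty}q^{-1}\log\log\|q\alpha\|^{-1}>0$, there are nonlinearizable commuting germs with rotation numbers $\alpha_j$.
\item[(c)] For every $r\ge4$ there are vectors for which the converse in \textup{(a)} fails.
\end{enumerate}
\end{corollary}

\subsection{Relation to previous work}
Moser's condition~\cite{Moser} is a simultaneous Diophantine one. It was weakened to conditions of Brjuno type by DeLatte~\cite{DeLatte}, Biswas~\cite{Biswas} and Raissy~\cite{Raissy}. The simultaneous Brjuno series is $\mathcal P(\alpha)$ with a single logarithm, so Corollary~\ref{cor:explicit} shows that it is not the optimal condition once $r\ge3$.

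The double logarithm is due to P\'erez Marco~\cite{PM93}, who proved that it gives the optimal condition for one germ without small periodic orbits. Biswas~\cite{Biswas} extended its sufficiency to commuting germs without periodic orbits, and this is the closest earlier positive result. The closest negative result is P\'erez Marco's construction of large centralisers for suitably chosen Liouville rotation numbers~\cite{PM95}. The theorems of \cite{ACE} and \cite{Si} concern particular maps, and we do not use them.

Several of our tools are borrowed. The quotient by one element of the group is Yoccoz's renormalization~\cite{Yoccoz}, applied to commuting germs in \cite{Biswas}. Comparing a map close to the identity with the trajectories of a vector field is a standard device in parabolic implosion; see \cite{BT}. Our construction of germs is a version of Yoccoz's inverse renormalization, in which the passage through surfaces with logarithmic ends follows P\'erez Marco~\cite{PM93,PM95}. What we add is the estimate on the kernel of a resonance, the resulting recursion, and a construction that matches it in every rank.

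\subsection{Outline of the proofs}
We lift the germs to an action of $\Lambda$ near $i\infty$.

\textbf{Step 1 (one resonance).} At a resonance $\xi$, the elements of the kernel are close to the flow of one vector field. Suppose that its nonlinearity costs a height $\lambda$. If a transverse trajectory were complete, the action would be linearizable. This gives the first inequality in \eqref{eq:chain}. A subharmonic function built from the flat structure of the vector field then produces a transverse path of depth $e^{c\xi\lambda}$. The kernel acts on the quotient along this path.

\textbf{Step 2 (induction on the rank).} We run a Newton scheme for $\Lambda$, and again for each kernel on its quotient. A later loss for a larger group forces the scheme of the kernel to have crossed the quotient already. This gives the second inequality in \eqref{eq:chain}.

\textbf{Step 3 (inverse renormalization).} Three kinds of moves insert a nonlinearity or change the period. Each one transforms a list of subgroups and half-planes on which they must act. A suitable infinite sequence of moves yields a nonlinearizable action.

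\textbf{Step 4 (scheduling).} The moves suggested by a chain may interfere with each other. A colouring argument retains a fixed fraction of the total gain.

\subsection{Organization}
Section~\ref{sec:prelim} contains preliminaries. Sections~\ref{sec:one}--\ref{sec:schedule} carry out the four steps. Section~\ref{sec:end} completes the proofs of the theorem and the corollary.

\section{Resonances and actions at infinity}\label{sec:prelim}

Constants $c,C>0$ depend only on $\Lambda$ and its basis. ``Large'' means larger than such a constant, and $o(1)$ tends to zero with the reciprocal of the current frequency, unless a limit at $i\infty$ is specified.

\subsection{Arithmetic}
If $A$ has a basis of height at most $H\ge2$, then by Cramer's rule the basis element $k$ of largest modulus satisfies
\begin{equation}\label{eq:largest}
 H^{-C}\le|k|\,\nu(A)\le H .
\end{equation}
Call $A$ \emph{thin} if $\nu(A)$ is large and $\hgt(A)\le\log\nu(A)$.

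\begin{lemma}\label{lem:arith}
Let $\xi$ be a large resonance of $K$, with homomorphism $P$.
\begin{enumerate}
\item[(a)] We have $\nu(K_\xi)\ge\cE(\xi)$ and $\hgt(K_\xi)\le\xi^C$. Some $g\in K$ has $P(g)=1$ and $\hgt(g)\le\xi^C$.
\item[(b)] Let $A\subset K$, $\hgt(A)\le\cE(\xi)/2$ and $P(A)=m\Z$ with $m\ge1$. Then $\nu(A)\le2\hgt(A)\xi/m$. If $A$ is thin and has rank at least two, $\xi/m$ is a resonance of $A$ with kernel $A\cap K_\xi$.
\item[(c)] Any resonance $\xi'>2\xi$ of $K$ satisfies $\xi'\ge\nu(K_\xi)/\xi^C\ge\cE(\xi)^{1/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The values of $P$ on a basis are $O(\xi^2)$, so (a) is linear algebra over $\Z$. In (b), some basis element $t$ of $A$ has $|P(t)|\ge m$, hence $|t|\ge m/(2\xi)$. This gives the inequality. For thin $A$ it implies $\xi/m\ge\hgt(A)$, and $P/m$ is the required homomorphism. In (c), equal kernels would give $\xi'<2\xi$ on evaluating at $g$. So (b) applies to $K_\xi$ and $\xi'$.
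\end{proof}

Consequently the groups $A$ in \eqref{eq:chain} are thin when $\xi_i$ is large, and every resonance of a thin group $A$ is at least $\nu(A)^{1/2}$. If $b$ is a large resonance of $K$ and $A\subset K$ has height at most $b/2$, then $A$ is asleep at $b$ exactly when $A\subset K_b$.

By induction on the rank, $\cB(K,S)$ does not increase when $S$ is enlarged. Hence deleting terms from a chain, or decreasing its gains, gives a chain. In particular we may assume $\ell_i\ge\xi_i^{-1/3}$, at the cost of $C\xi_1^{-1/3}$ in the total gain.

\subsection{Actions}
Write $\Hh_y=\{\Im Z>y\}$. A function is defined \emph{near the top} if, for each $a>0$, it is holomorphic on a cone $\{\Im Z>a|\Re Z|+y_a\}$. Limits at the top are taken in these cones. An \emph{action} is a homomorphism
\[
 t\longmapsto\rho^t=\id+t+E_t\qquad(t\in\Lambda)
\]
into maps defined near the top, with $E_t\to0$ there. A \emph{coordinate change} is a function near the top whose derivative tends to $1$. An action is \emph{linearizable} if a coordinate change conjugates it to the translations. It suffices to linearize a subgroup of rank two, since each $E_t$ then has a dense group of periods.

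A number $g\in\Lambda\cap(0,1]$ is a \emph{period} of $\rho$ if $E_g=0$. Then every $E_t$ is a Fourier series in $e^{2\pi i\omega Z}$, with frequencies $\omega\in g^{-1}\Z_{>0}$. If $|E_t|\le M$ on $\Hh_y$ and no frequency is below $N$, Schwarz's lemma gives $|E_t(Z)|\le Me^{-2\pi N(\Im Z-y)}$. Through $z=e^{2\pi iZ}$, commuting germs with rotation numbers $\alpha_j$ correspond to actions with period $1$, and the two notions of linearizability agree.

We use the following fact for Fatou coordinates. Let $G-\id\to g>0$ at the top. Let $\chi$ be defined on a fundamental half-strip of $G$ and induce a conformal embedding of the quotient into $\C/g\Z$, with $\chi\circ G=\chi+g$. This equation extends $\chi$ near the top, and $\chi$ is a coordinate change. Indeed, it is univalent on discs of growing radius, so it is asymptotically affine by Koebe's theorem, and the equation determines the slope.

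\begin{lemma}\label{lem:straight}
Let $\mu$ be a $g$-periodic Beltrami coefficient on $\C$ of small norm. There is a quasiconformal map $W$ with coefficient $\mu$ such that $W(0)=0$, $W(Z+g)=W(Z)+g$ and
\[
 |W(Z')-W(Z)-(Z'-Z)|\le C\|\mu\|_\infty\,(|Z'-Z|+g).
\]
\end{lemma}
\begin{proof}
Let $W_s$ fix $0$ and $g$ and have coefficient $s\mu/\|\mu\|_\infty$, for $|s|<1$. It commutes with translation by $g$ and depends holomorphically on $s$~\cite{AB}. For $0<|Z'-Z|<g$, the function $s\mapsto(W_s(Z')-W_s(Z))/g$ omits the integers. The theorems of Schottky and Schwarz give the estimate in this case. The general case follows by subdivision.
\end{proof}

\begin{lemma}\label{lem:beurling}
Let $0\le v\le M$ be subharmonic on $\Hh_0$. Suppose that each point of $\Hh_0$ is within $2/\xi$ of a curve which tends to the top and on which $v=0$. Then $v(Z)\le CMe^{-c\xi\Im Z}$.
\end{lemma}
\begin{proof}
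Beurling's projection theorem~\cite[Chapter III]{GM}, on discs of radius $4/\xi$, gives $\sup_{\Hh_{y+4/\xi}}v\le\theta\sup_{\Hh_y}v$ with an absolute constant $\theta<1$.
\end{proof}

\section{The geometry of one resonance}\label{sec:one}

\subsection{Markers and the main estimate}
We say that $t$ is \emph{flat} on $\Hh_y$ if $E_t$ extends there with $|E_t|\le|t|/2$. The next notion records, in the current coordinate, a nonlinearity that appears at a later resonance.

Let $b$ be a large resonance of a subgroup $K^*$. A \emph{marker at $b$} for $\rho$ consists of an action $\rho_*$ with a period, and a coordinate change $\beta$ with $\beta\circ\rho_*^t=\rho^t\circ\beta$. We require $\beta$ to be holomorphic on a half-strip $\cM=\{|\Re X|<10,\ \Im X>y_*\}$, and the following to hold.
\begin{itemize}
\item[(M1)] $|\beta'-1|\le\eta$ on $\cM$, where $\eta$ is small.
\item[(M2)] If $t\in K^*$ and $\hgt(t)\le\exp(b^{1/4})$, then $\rho_*^t$ is within $\exp(-\sqrt b)$ of the translation by $t$ on $\Hh_{y_*}$.
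\item[(M3)] No such $t\in K^*_b\setminus\{0\}$ is flat for $\rho_*$ on $\Hh_{y_*+b^{-1/2}}$.
\end{itemize}
The marker \emph{lies in} $\Hh_H$ if $\beta(\cM)\subset\Hh_H$. A marker will pass through the next proposition at most $r$ times. Each passage narrows $\cM$ by $1$ on each side, raises its base by $1/b$, and replaces $\eta$ by $C\eta+o(1)$. Markers will be created with $\eta=o(1)$ and with room for these changes, which we omit from the notation.

\begin{proposition}\label{prop:one}
Let $\xi$ be large, and let $\rho$ be a nonlinearizable action with a period $g\in K$, $g\ge1/\xi$. Suppose that no $E_t$ with $t\in K$ has a frequency below $\xi/2$. Let $g_1\in K$, and let $A\subset K$ have a basis $k_1,\dots,k_s$ with $s\ge2$. Assume that these elements have height at most $\xi^C$, and that:
\begin{itemize}
\item $|g_1-1/\xi|\le\exp(-\xi^{1/3})$ and $|k_j|\le k_1=\eps\le\exp(-\xi^{1/3})$;
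\item $|E_t|\le\exp(-\sqrt\xi)$ on $\Hh_{y_0}$, for $t=k_j$ and for $t=jg_1$, $0\le j\le\xi$;
\item the largest half-plane on which $k_1$ is flat is $\Hh_{y_0+\lambda}$, and $\lambda\ge\xi^{-1/3}$.
\end{itemize}
Then:
\begin{enumerate}
\item[(i)] $e^{c\xi\lambda}\le\log(1/\eps)$.
\item[(ii)] After a coordinate change, $k_1$ is a period and $|E_{k_j}|\le1$ on $\Hh_0$ for all $j$. Suppose that $A$ is awake at a resonance $b$ of a group containing $K$. Then every marker at $b$ that lay in $\Hh_{y_0}$ becomes a marker lying in $\Hh_H$, where $H=e^{c\xi\lambda}$.
\end{enumerate}
\end{proposition}

The proof occupies the rest of this section.

\subsection{The flat structure}
Write $\rho^{k_1}=\id+\eps u$ and $L=\log(1/\eps)$. The decay of $E_{k_1}$ gives $\lambda\le L$. By the three-lines theorem, $|u|\le\eps^{-1/100}$ above the height $y_0+\frac{199}{200}\lambda$. Move the origin to that height, and from now on write $\lambda$ for $\lambda/200$. Put
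\[
 h=\xi^{-1/2}=o(\lambda),\qquad \delta=\eps^{1/20}.
\]
Fixed powers of $\xi$ and $L$ are smaller than $\eps^{-1/100}$. Hence $|u'|,|u''|\le\eps^{-1/50}$ on $\Hh_{h/10}$.

The \emph{flat coordinate} $\zeta=x+iy$ is defined off the zeros of $u$ by $d\zeta=dZ/u$, and is normalized at the top by $\zeta-Z\to0$. We call $y$ the flat height, and a curve along which $x$ is constant a \emph{vertical trajectory}. On $\Hh_\lambda$ we have $|\zeta-Z|\le1/\xi$. Let $\Phi$ denote a local inverse of $\zeta$. Since $\Phi'=u\circ\Phi$ and $\Phi''/\Phi'=u'\circ\Phi$, the map $\Phi$ extends to the flat disc of radius $10\delta$ about any point of $\Hh_{h/4}$ where $u\ne0$. On this disc it moves by $o(h)$, and $u\circ\Phi$ varies by a factor $1+o(1)$.

\begin{lemma}\label{lem:ratio}
On $\Hh_{h/4}$, the map $\rho^{k_j}$ is $\zeta\mapsto\zeta+k_j+O(\eps^{1.9})$ in the flat coordinate. The maps $R_j=\rho^{jg_1}$, $0\le j\le\xi$, multiply $d\zeta$ by $1+O(\eps^{0.9})$, and change the flat height of a point of $\Hh_{\lambda+1}$ by $O(\eps^{0.9})$.
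\end{lemma}
\begin{proof}
Write $Y_j=\rho^{k_j}-\id$. Commutation gives
\[
 Y_1(Z+Y_j)-Y_1(Z)=Y_j(Z+Y_1)-Y_j(Z).
\]
By Taylor's formula, $|Y_1'Y_j-Y_j'Y_1|\le m(Z)(|Y_1|^2+|Y_j|^2)$, where $m(Z)$ bounds $|Y_1''|$ and $|Y_j''|$ near $Z$. So the spherical derivative of $Y_j/Y_1$ is at most $m(Z)$, which is small and decays exponentially. Integrating from the top gives $|Y_j|\le2|Y_1|$ on $\Hh_{h/10}$. This improves the bound on $m$ to $O(\eps^{0.95})$ on $\Hh_{h/5}$, and a second integration gives $Y_j/Y_1=k_j/k_1+O(\eps^{0.95})$. The first assertion now follows from $\Phi(\zeta+s)=\Phi(\zeta)+\Phi'(\zeta)(s+O(s^2\eps^{-1/50}))$.

For the others, use $Y_1\circ R_j=R_j(Z+Y_1)-R_j(Z)$. This equals $R_j'Y_1$ up to a relative error $O(|Y_1|\sup|R_j''|)$, and $R_j''$ decays exponentially.
\end{proof}

Follow the vertical trajectories downwards from the top. Let $y^*$ be the supremum of the flat heights at which they first reach the line $\Im Z=h$. Then $\Phi$ is univalent on $\{y>y^*\}$, and continues to $\{y>y^*-10\delta\}$. We claim that
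\begin{equation}\label{eq:ystar}
 \lambda-h<y^*\le\lambda+1/\xi .
\end{equation}
The upper bound is clear. If $y^*\le\lambda-h$, Koebe's theorem on the cylinder gives $|\Phi'|\le\xi^C$ for $y\ge\lambda-h/2$. As $\Phi'-1$ has no frequency below $\xi/2$, it is $o(1)$ for $y\ge\lambda-h/4$. Then $k_1$ is flat on $\Hh_{\lambda-h/8}$, contrary to the definition of $\lambda$.

A \emph{descent} is a path from the top in $\Hh_{h/2}\setminus\{u=0\}$ whose development in $\zeta$ is a graph $x=f(y)$, $y>y_-$. We require $f$ to be $\eps^{-1/2}$-Lipschitz and constant for $y\ge\lambda+1/\xi$, and we allow $y_-=-\infty$. After a translation by a period, the constant lies in $[0,1]$.

\begin{lemma}\label{lem:quotient}
Suppose there is a descent with $y_-\le y^*-10$. Then there is a coordinate change $\chi\circ\zeta$ after which $k_1$ is a period and $|E_{k_j}|\le1$ on a half-plane for all $j$. If $y_-=-\infty$, this half-plane is $\C$. The function $\chi$ is holomorphic on
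\[
 \mathcal C=\{y>y^*-\delta,\ |x|<\eps^{-0.6}(2+y-y^*)\},
\]
satisfies $\chi'=1+o(1)$ there, and maps $\mathcal C$ at least $(y^*-y_-)/2$ above the boundary of the half-plane.
\end{lemma}
\begin{proof}
Continue $\Phi$ along the graph, and then horizontally to the strip $|x-f(y)|<10\eps$. By Lemma~\ref{lem:ratio}, the maps $\rho^{k_j}$ lift to commuting maps $G_j=\zeta+k_j+O(\eps^{1.9})$. This formula holds on discs of radius $\delta$, so $G_j'=1+O(\eps^{1.85})$. Also $G_j$ changes $x-f(y)$ by $k_j+o(\eps)$.

For $p$ on the graph and $0\le s\le1$, put $J(p+s\eps)=p+s(G_1(p)-p)$. Then $J-\id$ has Lipschitz constant $O(\eps^{0.4})$. Extend the Beltrami coefficient of $J$ with period $\eps$, and by zero below $y_-$. Let $W$ be given by Lemma~\ref{lem:straight}. The map $\chi=W\circ J^{-1}$ is conformal between the graph and its image under $G_1$, and extends holomorphically by $\chi\circ G_1=\chi+\eps$. In this coordinate each $G_j$ has displacement $O(\eps)$ and commutes with translation by $\eps$. It therefore extends to $W(\Hh_{y_-+1})$.

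On $\{y>y^*-2\delta\}$ the function $G_1-\id-\eps$ is periodic and tends to zero, so it is $O(\eps^{1.9}e^{-(y-y^*)})$. By \eqref{eq:ystar} the graph stays within $|x|\le\eps^{-1/2}$ there. An iterate of $G_1$ thus brings any point of $\mathcal C$ to the strip, with a vertical drift $O(\eps^{0.3})=o(\delta)$ and derivative $1+o(1)$. So $\chi$ extends to $\mathcal C$. Lemma~\ref{lem:straight} and Cauchy's estimate on discs of radius $\eps$ give the remaining assertions.
\end{proof}

\subsection{The double logarithm}
\begin{proof}[Proof of Proposition~\ref{prop:one}\textup{(i)}]
Every vertical trajectory from the top reaches the line $\Im Z=h$. Otherwise it would be a descent with $y_-=-\infty$. The $E_{k_j}$ in Lemma~\ref{lem:quotient} would then be bounded entire functions, hence zero, and $\rho$ would be linearizable.

Work on the cylinder $\Hh_0/g\Z$, completed by the point at the top. Put $\tau=3L/\sqrt h$, and let $O$ be the component of $\{|u|<\tau\}$ containing the top. We show that $O$ meets the line $\Im Z=h$. If not, $u$ maps $O$ properly onto a disc, with degree $n\le gL/(2\pi h)$ by Jensen's formula. For $\tau/2<s<\tau$, every vertical trajectory from the top crosses the level set $O\cap\{|u|=s\}$. These trajectories have transverse measure $|dx|$ of total mass $g$, and $|dx|\le|dZ|/|u|$. Hence the level set has length at least $gs$. The set $\{|u|\ge\tau/2\}$ lies below height $\lambda\le L$. The coarea formula and the Cauchy--Schwarz inequality give
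\[
 \frac{g\tau^2}4\le\iint_{O\cap\{|u|\ge\tau/2\}}|u'|
 \le(gL\cdot\pi\tau^2n)^{1/2}\le\frac{g\tau L}{\sqrt{2h}},
\]
which contradicts the choice of $\tau$.

So $|u|<\tau$ along a curve from the top to height $h$. By Lemma~\ref{lem:ratio}, $|u|\le2\tau$ on its images under the $R_j$ and their translates by $g\Z$. Lemma~\ref{lem:beurling}, applied to $\log^+(|u|/2\tau)\le L$ on $\Hh_{2h}$, gives $|u|\le6\tau$ above height $2h+C(\log L)/\xi$. Since $u-1$ has no frequency below $\xi/2$, it follows that $\lambda\le2h+C\log(L\xi)/\xi$. As $\xi^{-1/2}=o(\lambda)$, this proves (i).
\end{proof}

\subsection{A deep descent}
\begin{lemma}\label{lem:deep}
For a small constant $c_1>0$ and $D=e^{c_1\xi\lambda}$, there is a descent with $y_-\le y^*-D$.
\end{lemma}
\begin{proof}
By (i) we may assume $D\le L$. Suppose there is no such descent. Define the cost of a path in $\Hh_h\setminus\{u=0\}$ to be $\int(dy)^++\eps^{1/2}|d\zeta|$. Let $\kappa(Z)$ be the infimum of the costs of paths from $\overline{\Hh_\lambda}$ to $Z$. This function is locally Lipschitz, and in the flat coordinate
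\begin{equation}\label{eq:kappa}
 |\kappa_x|\le\eps^{1/2},\qquad \kappa_y\ge-\eps^{1/2}.
\end{equation}
Let $\mathcal V=\{h<\Im Z\le\lambda,\ \kappa<\delta\}$, taken modulo $g$.

\emph{The flat area of $\mathcal V$.}
From each point of $\mathcal V$, the downward vertical trajectory reaches the line $\Im Z=3h/4$ within flat length $2D$. Otherwise, join a vertical trajectory from the top, a path of cost less than $\delta$, and this long trajectory. Lower each point in the flat coordinate by the cost accumulated up to it along the middle path. The result is a descent with $y_-\le y^*-D$.

In particular $\mathcal V$ stays away from the zeros of $u$, near which trajectories are slow. Each of these trajectories crosses the band $3h/4<\Im Z<h$. By Cauchy--Schwarz, the integral of $|u|^2\,|dy|$ over its part in the band is at least $(h/4)^2/(2D)$. Integrate over $\mathcal V$ against the flat area $|u|^{-2}dA$, which the vertical flow preserves. The band has Euclidean area $gh/4$, so
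\begin{equation}\label{eq:area}
 \iint_{\mathcal V}|u|^{-2}\,dA\le16D^2/h .
\end{equation}

\emph{A subharmonic function.}
Let $\vartheta$ equal $1$ on $[0,\delta/2]$, vanish beyond $\delta$, and be affine in between. Put $F=\vartheta(\kappa)/u$ on $\Hh_h$. Then
\[
 \bar\partial F=\vartheta'(\kappa)\,\frac{\kappa_x+i\kappa_y}{2|u|^2}=-im+e,
 \qquad m\ge0,\quad\|e\|_{L^1}\le\eps^{0.4},
\]
by \eqref{eq:kappa} and \eqref{eq:area}, with $m$ and $e$ supported in $\mathcal V$. Let $e_1$ be the convolution of $e$, on the cylinder, with $g^{-1}(\cot(\pi Z/g)+i)$. Then $\bar\partial e_1=e$, and $e_1$ decays exponentially at the top. The form $-\Im((F-e_1)\,dZ)$ is closed and has no period around the top. Its primitive $V$ satisfies $\Delta V=2m\ge0$. Normalize it by $V+\Im Z\to0$ at the top.

By \eqref{eq:area}, the integral of $|\nabla V|$ between the heights $h$ and $\lambda+3$ is at most $\xi^C(1+\lambda)D$. Bound $V$ by its mean on a disc of radius $1/(2\xi)$, and move this disc vertically to height $\lambda+2$. This gives
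\begin{equation}\label{eq:Vupper}
 V+\lambda\le\xi^C(1+\lambda)D\qquad\text{on }\Hh_{2h}.
\end{equation}

\emph{Curves on which $V$ is small.}
By \eqref{eq:ystar}, some vertical trajectory $\Gamma$ runs from the top to the line $\Im Z=2h$ at flat heights greater than $\lambda-h$. By Lemma~\ref{lem:ratio}, each $R_j(\Gamma)$ is nearly vertical in the flat coordinate, and its flat heights exceed $\lambda-3h/2$. Hence $\kappa\le\eps^{1/2}$ along it. So $e$ vanishes on the flat discs of radius $\delta/4$ about its points, and these contain Euclidean discs of radius $\delta|u|/10$. Thus
\[
 |e_1|\le C\eps^{0.4}\bigl(\delta^{-1}|u|^{-1}+\xi\bigr)\quad\text{on }R_j(\Gamma),
 \qquad\int_{R_j(\Gamma)}|e_1|\,|dZ|\le\eps^{0.3}.
\]
It follows that $V\le-y+\eps^{0.3}\le-\lambda+2h$ on $R_j(\Gamma)$.

Apply Lemma~\ref{lem:beurling} to $(V+\lambda-2h)^+$ on $\Hh_{3h}$. The mean of $V$ on a horizontal line is a convex function of its height, so at height $\lambda/2$ it is at least $-\lambda/2$. With \eqref{eq:Vupper} we obtain
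\[
 \lambda/4\le\xi^C(1+\lambda)D\,e^{-c\xi\lambda/3}.
\]
This is false for small $c_1$, because $\xi\lambda\ge c\xi^{2/3}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:one}\textup{(ii)}]
Use the coordinate of Lemma~\ref{lem:quotient} for the descent of Lemma~\ref{lem:deep}, and translate the half-plane to $\Hh_0$. It remains to transfer a marker $\beta$. Composing with a translation by a period, we may assume that it sends the midpoint of the base of $\cM$ to a point with real part in $[0,1]$.

As $A$ is awake at $b$, \eqref{eq:largest} gives $\eps\ge b^{-3}$. By (M2), $\rho_*^{k_1}$ and $\rho_*^{g_1}$ differ from translations by $o(\eps^2)$. The identity $\rho^{k_1}\circ\beta=\beta\circ\rho_*^{k_1}$ then gives $u\circ\beta=1+O(\eta)$.

The images of the horizontal segments of $\cM$ are nearly horizontal curves which go round the cylinder. They sweep out everything above the lowest one, which we call $\gamma$. Up to an error $O(e^{-\sqrt\xi})$, translation by $g_1$ moves $\gamma$ along itself, so the height of $\gamma$ varies by less than $2/\xi$. Since $k_1$ is flat above $\gamma$, we get $\gamma\subset\Hh_{\lambda-2/\xi}$.

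Thus Lemma~\ref{lem:ratio} applies on $\beta(\cM)$. The function $\zeta\circ\beta$ has derivative $1+O(\eta)$, and it commutes with translation by $\eps$ up to $O(\eps^{1.9})$. So the flat height varies by $O(\eps^{0.9})$ along $\gamma$. Every vertical trajectory from the top stays in $\Hh_h$ until it meets $\gamma$. Hence $\gamma$ lies at flat heights greater than $y^*-\delta$, and $\zeta\circ\beta(\cM)\subset\mathcal C$. The map $\chi\circ\zeta\circ\beta$ is the required marker, and it lies in $\Hh_{D/2}$.
\end{proof}

\section{A nonlinearizable action gives a chain}\label{sec:newton}

\subsection{The Newton scheme}
Let $K$ have rank at least three, and let $\rho$ have a period $g\in K$. Fix a basis $t_j$ of $K$ of least height. We consider large $N$ which bound $1/g$, $\hgt(g)$ and $\hgt(K)$. For a frequency $\omega\in g^{-1}\Z_{>0}$ put $\|\omega K\|=\max_j\operatorname{dist}(\omega t_j,\Z)$.

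A large frequency $\xi$ is a \emph{weak resonance} if $\|\xi K\|\le\exp(-\sqrt\xi)$ and the integers $P(t_j)$ nearest to the $\xi t_j$ are coprime. We again write $K_\xi=\ker P$. Two weak resonances differ by a factor greater than two, since otherwise the integer minors of their homomorphisms would vanish. Call $k\in K_\xi$ \emph{short} if $0<\hgt(k)\le\exp(\xi^{1/4})$. A short element satisfies $|k|\le\exp(2\xi^{1/4})\|\xi K\|$.

We say that $\rho$ is at \emph{stage} $N$ with \emph{front} $y$ if:
\begin{itemize}
\item[(S1)] $|E_{t_j}|\le1$ on $\Hh_y$, and these functions have no frequency below $N$;
\item[(S2)] for each weak resonance $\xi<N$ with $\|\xi K\|\le\exp(-\sqrt N)$, some short $k\in K_\xi$ satisfies $|E_k|\le|k|$ on $\Hh_y$.
\end{itemize}
Put $\sigma=N^{-1/3}$. By (S1), every $t\in K$ of height at most $\exp(\sqrt N)$ satisfies $|E_t|\le\exp(-N^{2/3})$ on $\Hh_{y+\sigma}$.

If there is a weak resonance $\xi\in[N,2N)$, define its \emph{loss} $\lambda\ge0$ as the infimum of the $s\ge0$ such that some short element of $K_\xi$ is flat on $\Hh_{y+s}$. Otherwise put $\lambda=0$.

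\begin{lemma}\label{lem:newton}
There is a $g$-periodic change of coordinate $\Theta=\id-\psi$, with $|\psi|,|\psi'|\le\exp(-\sqrt N)$ on $\Hh_{y+\lambda+3\sigma}$, after which $\rho$ is at stage $2N$ with front $y+\lambda+4\sigma$.
\end{lemma}
\begin{proof}
Let $\omega\in[N,2N)$. Commutation shows that the coefficient of $e^{2\pi i\omega Z}$ in $E_t$ is $\psi_\omega(e^{2\pi i\omega t}-1)$, with $\psi_\omega$ independent of $t\in K$. If $\|\omega K\|>\exp(-\sqrt{2N})$, then $|\psi_\omega|e^{-2\pi\omega y}\le\exp(\sqrt{2N})$.

Otherwise $\omega$ is a multiple of a weak resonance $\xi<2N$ with $\|\xi K\|\le\|\omega K\|$. By (S2) or the definition of $\lambda$, a short $k\in K_\xi$ has $|E_k|\le|k|$ on $\Hh_{y+\lambda+\sigma}$. Since $\omega|k|\le1/2$, we have $|e^{2\pi i\omega k}-1|\ge|k|$. Hence $|\psi_\omega|e^{-2\pi\omega(y+\lambda+\sigma)}\le1$.

So $\psi=\sum_{N\le\omega<2N}\psi_\omega e^{2\pi i\omega Z}$ satisfies the stated bounds, and conjugation by $\Theta$ removes the frequencies below $2N$. The short elements needed for (S2) have $|E_k|=o(|k|)$ on $\Hh_{y+\lambda+2\sigma}$. Conjugation multiplies their displacements by $1+o(1)$, so (S2) persists.
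\end{proof}

Iterate the lemma, and call a weak resonance \emph{essential} if $\lambda\ge10\sigma$. Apart from the essential losses, the front rises in total by $O(N^{-1/3})$, where $N$ is the initial stage. If the fronts stay bounded, the coordinate changes converge and linearize $\rho$.

Suppose that $\rho$ is not linearizable and $\xi$ is essential. Let $A\subset K_\xi$ have rank at least two and height at most $\xi^C$. Its largest basis element is short, so it is not flat on any half-plane larger than $\Hh_{y+\lambda}$. Proposition~\ref{prop:one} therefore applies with $y_0=y+\sigma$, and with a number at least $\lambda/2$ in place of $\lambda$. For $A=K_\xi$, part (i) and \eqref{eq:largest} give
\begin{equation}\label{eq:loglog}
 e^{c\xi\lambda}\le\log\nu(K_\xi).
\end{equation}
The form $P(t)-\xi t$ vanishes at $g$ and equals $-\xi t$ on $K_\xi$, so it is at most $\xi^C\hgt(t)/\nu(K_\xi)$ in modulus. By \eqref{eq:loglog}, $\xi$ is a resonance of $K$ in the sense of Section~1.

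Each essential resonance also gives a marker at $\xi$. Take for $\rho_*$ the action at this stage, $y_*=y+2\sigma$ and $\beta=\id$. Composing with the inverses of the maps $\Theta$ gives a marker for the action at each earlier stage.

\subsection{Induction on the rank}
\begin{proposition}\label{prop:necessary}
There is $c_0>0$ with the following properties. Let $\rho$ be nonlinearizable and at a large stage for $K$, with front $0$.
\begin{enumerate}
\item[(a)] The essential resonances $\xi_i$, with gains $c_0\lambda_i$, form an $\varnothing$-chain of $K$, and $\sum\lambda_i=\infty$.
\item[(b)] Let $K$ be thin, and let $S$ be an unbounded discrete set of resonances of groups containing $K$. Suppose that at each $b\in S$ at which $K$ is awake there is a marker lying in $\Hh_H$, where $H\ge10$. Then $\cB(K,S)\ge c_0H/4$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use induction on the rank. In (a), the sum diverges because $\rho$ is not linearizable; put $S=\varnothing$ in this case.

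In (b), keep only the stages whose front is at most $H/2$. At these stages the given markers, composed with the maps $\Theta$, lie in $\Hh_{H-1}$. Let $b=b(K,S)$. By Lemma~\ref{lem:arith}(b), some $b/m$ is a resonance of $K$, whose kernel $K'$ lies in the kernel of $b$. Let $k$ be the largest element of a basis of $K'$ of height at most $b^C$.

Suppose that a stage $N\ge\nu(K')^{1/2}$ is kept. By (S1) and \eqref{eq:largest},
\[
 |E_k|\le b^Ce^{-N}=o(|k|)\qquad\text{on }\Hh_{H-2}.
\]
Pulling back by the marker at $b$ contradicts (M3). So only stages below $\nu(K')^{1/2}$ are kept. By Lemma~\ref{lem:arith}(c), their essential resonances satisfy $\xi_i\le2b$. The front exceeds $H/2$ after the last kept stage, so $\sum\lambda_i\ge H/4$.

In both cases it remains to check \eqref{eq:chain}. The first inequality follows from \eqref{eq:loglog}. For the second, put $S'=S\cup\{\xi_j\}$, and let $A\subset K_{\xi_i}$ be one of the subgroups in Definition~\ref{def:main}, of rank at least three. If $A$ is awake at $b'\in S'$, then either $b'=\xi_j$ with $j>i$, or $b'\in S$ and $K$ is awake at $b'$. In either case there is a marker at $b'$ for the stage of $\xi_i$, lying in the half-plane $\Hh_{y_0}$ of that stage.

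Proposition~\ref{prop:one}(ii) gives a coordinate in which $A$ has a period $k_1$ and all these markers lie at height at least $e^{c\xi_i\lambda_i}$. There are no frequencies below $1/k_1$, so the action is at stage $1/k_1$ for $A$, with front $0$. By induction,
\[
 \cB(A,S')\ge\tfrac14c_0\,e^{c\xi_i\lambda_i}\ge e^{c_0\xi_i\lambda_i},
\]
provided that $c_0\le c/2$ and $\xi_i$ is large.
\end{proof}

\section{Inverse renormalization}\label{sec:inverse}

\subsection{States and moves}
A \emph{state} is a finite decreasing sequence of subgroups starting with $\Lambda$, called \emph{layers}, with a nonincreasing sequence of \emph{floors} in $[-\infty,\infty)$. The floor of an element is that of the last layer containing it. An action \emph{realizes} the state at time $x$ if
\[
 |E_t|\le\exp(-x^{1/3})\quad\text{above the floor of }t,\qquad\text{whenever }\hgt(t)\le x .
\]
A floor $-\infty$ forces $E_t=0$. Lowering floors makes a state harder to realize. Two consecutive layers can be \emph{merged} by lowering the floor of the larger one to that of the smaller one.

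A move has a large \emph{time} $\xi$, and we put $\sigma=\xi^{-1/2}$. It acts on one layer $K$, and it lowers the floors of all layers above $K$ by $\sigma$. Before the move, all finite floors must lie in $[-\xi,\xi]$. There are three kinds.
\begin{itemize}
\item[(A)] The time $\xi$ is a resonance of $K$, and $K$ has floor $y$. The \emph{gain} $\ell\in[\sigma,\xi]$ satisfies $\exp(20\xi\ell)\le\log\nu(K_\xi)$, and the higher floors are at least $y+\ell+\sigma$. The layers below $K$ have finite floors and lie in a subgroup $T\subset K_\xi$, the \emph{passenger}, which is zero or satisfies $\log\nu(T)\ge\exp(\xi^3)$. After the move, the layers from $K$ downwards are $K\supset K_\xi\supset T$, with floors
\[
 y+\ell-\sigma,\qquad y-\exp(20\xi\ell),\qquad-\exp(\xi^3).
\]
\item[(B)] This is as in (A), but $K$ is the last layer and has rank two, and no bound on $\exp(20\xi\ell)$ is required. After the move $K_\xi$ has floor $-\infty$.
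\item[(C)] The last layer is $K=\Z g$, with $1/\xi\le g\le1$ and $\hgt(g)\le\xi$. Its floor is arbitrary. The move deletes this layer.
\end{itemize}
Put $h=y+\ell$ in (A) and (B). In (C), let $h$ be the lowest floor after the move.

\begin{proposition}\label{prop:step}
Suppose that $\rho$ has a period and realizes the state after a move at a time $x\ge\cE(\xi)^{1/2}$. Then a conjugate $\tilde\rho=\cD^{-1}\rho\cD$ has a period and realizes the state before the move at time $\xi$. Moreover:
\begin{enumerate}
\item[(a)] $\cD$ is holomorphic on $\{|\Re Z|<3,\ \Im Z>h+\sigma/2\}$. There $|\cD'-1|\le e^{-\sqrt\xi}$, and $|\cD-\id|\le e^{-\sqrt\xi}$ below height $h+10\xi$.
\item[(b)] Suppose the move is of kind \textup{(A)} and $x\ge\nu(K_\xi)^{1/2}$. Let $k$ be the largest element of a basis of $K_\xi$ of least height. Then $|\tilde\rho^k-\id|>100|k|$ at a point of $\Hh_{h-\sigma}$.
\end{enumerate}
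\end{proposition}
\begin{proof}
Translate so that $h=0$. Put $\eta=\exp(-x^{1/3})$ and $\Xi=\exp\exp(41\xi^2)$. The hypothesis on $x$ gives $\eta\le\Xi^{-100}$. In (A) and (B), choose $g\in K$ as in Lemma~\ref{lem:arith}(a), so that $\xi g=1+o(1)$. In all cases put
\[
 w=e^{2\pi iX/g},\qquad\Psi=\frac g{2\pi i}\log\varphi(w),\qquad U=\frac{dX}{d\Psi},
\]
where in the three cases respectively
\[
 \varphi=1-e^{-w},\quad\frac w{1+w},\quad w;\qquad
 U=\frac{e^w-1}w,\quad1+w,\quad1 .
\]
We work on the disc $|w|<\exp(40\xi^2)$ in (A) and (B), and on $\Im X>\sigma/4$ in (C).

\emph{Gluing.}
From each zero $w_n$ of $\varphi$, cut along $w_n+[0,\infty)$. Choose the branch of $\Psi$ on the cut disc which is close to $X$, with $0<\Re X<g$, near $w=0$. In (B) the branch matters only near $w=0$ and near the cut. The values of $\Psi$ on the lower side of a cut exceed those on the upper side by $g$.

Choose a smooth function $\vartheta$ off the cuts which equals $1$ near their lower sides. We take it supported in the sets $-\min(\Re s,1)<\Im s<0$, where $s=w-w_n$, with $|\nabla\vartheta|\le C/\min(|s|,1)$. In (A) and (B) we have $|\varphi|\le2$ on these sets, so $\Im\Psi\ge-g$. Hence in every case $E_g(\Psi-g)$ is defined there. Put
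\[
 \widehat\Psi=\Psi+\vartheta\,E_g(\Psi-g).
\]
The two sides of each cut are now related by $\rho^g$, so $\widehat\Psi$ continues across a cut after composition with $\rho^{\pm g}$. In the coordinate $\Psi$, the gradient of $\vartheta$ is at most $\Xi$, also near the zeros. So these continuations of $\widehat\Psi\circ\Psi^{-1}$ are within $\eta^{1/2}$ of the identity in $C^1$.

Let $\mu$ be the Beltrami coefficient of $\widehat\Psi$, lifted to the $X$-plane and extended by zero. It is $g$-periodic, and $\|\mu\|_\infty\le C\eta^{1/2}$. Take $W$ from Lemma~\ref{lem:straight} and put $\cD=\widehat\Psi\circ W^{-1}$. This function is holomorphic, and it extends near the top by $\cD(Z+g)=\rho^g\cD(Z)$. Thus $g$ is a period of $\tilde\rho$. Above height $\sigma/4$ we have $|\Psi'-1|\le e^{-1.5\sqrt\xi}$. Together with Lemma~\ref{lem:straight}, Cauchy's estimate and $O(\xi)$ applications of $\rho^{\pm g}$, this proves (a).

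\emph{Elements outside $K$.}
Let $t\notin K$ have height at most $\xi$. Subtract a multiple of $g$ to get $t'\in[0,g)$. Then $t'$ has the same floor as $t$, its height is at most $\xi^C\le x$, and $\tilde E_t=\tilde E_{t'}$. By (a), $\cD^{-1}\rho^{t'}\cD$ is defined on a period strip above the earlier floor of $t$, with error at most $2\eta+2e^{-\sqrt\xi}$. This finishes case (C), where $\tilde E_t=0$ for $t\in K$.

\emph{Elements of $K$.}
Let $t\in K$ have height at most $\xi$, and put $k=t-P(t)g\in K_\xi$. Then $\tilde E_t=\tilde E_k$ and $|k|\le\xi^C/\nu(K_\xi)$. On $\Hh_{-2\ell}$ we have $|w|\le e^{13\xi\ell}$. In case (A) this gives
\[
 |U|\le\exp(e^{13\xi\ell}),\qquad\Im\Psi\ge-e^{13\xi\ell}.
\]
So $\widehat\Psi$ takes values above the later floor of $k$.

At each point of $\Hh_{-\ell-\sigma/2}$ where $U\ne0$, the inverse of $\Psi$ is defined and nearly affine on a disc of radius $\exp(-e^{14\xi\ell})$. This radius is much larger than $|k|+\eta^{1/2}$. Hence the equation
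\[
 \widehat\Psi(\widehat G(X))=\rho^k(\widehat\Psi(X))
\]
has a unique solution with $\widehat G(X)$ in the image of this disc, and $|\widehat G(X)-X|\le e^{-\xi}$. The solutions on the two sides of a cut agree, because $\rho^k$ commutes with $\rho^g$. The map $W\widehat GW^{-1}$ is locally $\cD^{-1}\rho^k\cD$, so it is holomorphic. Being bounded, it extends over the images of the zeros of $U$. It continues $\tilde\rho^k$ to $\Hh_{-\ell}$, with error at most $\exp(-\xi^{1/3})$.

If $t$ is in the passenger, then $k=t$ and its earlier floor is at least $-3\xi$. The same argument applies with $3\xi$ in place of $\ell$, by the bound on $\nu(T)$ and the later floor of $T$.

In case (B) we have $E_k=0$. Away from the cut and the support of $\vartheta$, the equation is then independent of the branch of $\Psi$, and $\widehat G$ is the time-$k$ map of the vector field $U$. This includes the zero $w=-1$. Since $|U|\le e^{14\xi^2}$ and $|k|\le\xi^C/\cE(\xi)$, the same conclusion holds.

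Finally, under the hypothesis of (b), \eqref{eq:largest} gives $\eta^{1/2}=o(|k|)$. Just above the cut at $w=10$, the displacement of $\widehat G$ is $(1+o(1))Uk$, with $|U|>2000$. The map $W$ changes it by $o(|k|)$. This proves (b).
\end{proof}

\subsection{Infinite plays}
A \emph{play} is a sequence of moves whose times satisfy $\xi_{n+1}\ge\cE(\xi_n)^{1/2}$. Between moves we may lower floors and merge layers. A \emph{top move} is a move of kind (A) on the layer $\Lambda$.

\begin{proposition}\label{prop:play}
Suppose that an infinite play starts from the state $\Lambda\supset\Z$ with floors $0$ and $-\infty$, and has the following properties.
\begin{itemize}
\item The gains of its top moves have infinite sum.
\item The decreases of the floor of $\Lambda$ have finite sum.
\item A top move at time $\xi$ is followed by a move at a time at least $\nu(\Lambda_\xi)^{1/2}$.
\end{itemize}
Then there is a nonlinearizable action with period $1$.
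\end{proposition}
\begin{proof}
The action by translations realizes every state at every time. Start from it after the $n$th move, and apply Proposition~\ref{prop:step} backwards. We obtain actions $\rho_n$ with period $1$ and $|E_{\pm\alpha_j}|\le1$ on $\Hh_0$. A subsequence converges to an action $\rho$ with period $1$.

Suppose that $\rho$ is linearizable. Then there is $H>0$ such that all orbits starting in $\Hh_H$ stay in $\Hh_1$, and $|\rho^k-\id|\le\frac32|k|$ on $\Hh_H$ for every $k\in\Lambda$. For each fixed $k$, we therefore have $|\rho_n^k-\id|\le2|k|$ on $\Hh_H$ for infinitely many $n$.

Follow this bound forwards through the play, for small $k$. Suppose that before some move it holds with a constant $a\le10$ on the half-plane at distance $G\ge0$ above the floor of $\Lambda$. We use Proposition~\ref{prop:step}(a) and periodicity.
\begin{itemize}
\item After a move which is not a top move, the bound holds with constant $a(1+\sigma)$ at distance $G+4\sigma(1+G)$.
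\item After a top move with gain $\ell<G+\sigma$, it holds with constant $a(1+\sigma)$ at distance $G-\ell+5\sigma(1+G)$, which is positive.
\item Lowering the floor of $\Lambda$ adds the same amount to $G$.
\end{itemize}
This evolution of $G$ does not depend on $k$, and the constants stay below $10$. The gains have infinite sum, while the numbers $\sigma$ and the lowerings are summable. So there is a first top move with $\ell\ge G+\sigma$. Take for $k$ the element given by Proposition~\ref{prop:step}(b) for this move. It is much smaller than every earlier $\sigma$, so the bound does reach this move. It then holds on $\Hh_{h-\sigma}$, which contradicts (b).
\end{proof}

\section{From a chain to a play}\label{sec:schedule}

\subsection{Removing one layer}
A move of kind (A) creates a new layer far below the others. We now show how to remove it. Call $(A,S,M)$ \emph{certified} if $A$ is thin, $S$ is an unbounded discrete set of resonances of groups containing $A$, the number $M$ is large, and
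\[
 M\le\min\{\log\nu(A),\ \cB(A,S)\}.
\]
Put $b=b(A,S)$. A subgroup $T\subset A$ is an \emph{admissible passenger} if it is zero, or if
\[
 \hgt(T)\le\nu(A)^{1/2},\qquad\log\nu(T)\ge\exp(8b^3).
\]
By Lemma~\ref{lem:arith}(b), $T$ lies in the kernel of every resonance in $[\nu(A)^{1/2},2b]$ of a subgroup containing $T$.

\begin{lemma}\label{lem:job}
To each certified triple one can attach a finite play, called its \emph{job}, and possibly a certified triple $(A^*,S,M^*)$, called its \emph{remainder}. The times, the gains and the remainder depend only on $(A,S,M)$, and the following holds.

Suppose that $A\ne\Lambda$ is a layer, and that the floors down to that of $A$ lie in $[-\sqrt M,\sqrt M]$. Suppose that the lower layers lie in an admissible passenger $T$ and have floors at least $-\nu(A)^{1/2}$. Then the job can be played, and:
\begin{enumerate}
\item[(1)] Its times lie in $[\nu(A)^{1/2},2b]$, except that it may end with a move \textup{(C)} at a later time, at most $\exp\exp(8b^3)$. In that case there is no remainder.
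\item[(2)] The layer $A$ disappears, and each higher floor decreases by at most $\nu(A)^{-1/10}$.
\item[(3)] If there is a remainder, then $A^*$ is the kernel of the last move, has smaller rank than $A$, and is asleep at $b$. The only layers left in place of $A$ and those below it are $A^*\supset T$. The floors down to that of $A^*$ lie in $[-\sqrt{M^*},\sqrt{M^*}]$. If there is no remainder, no such layer is left and $T=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on the rank. First lower the floor of $A$ until it is exactly $2\sqrt M$ below the next one. Our choices will then be independent of the state. The passenger never influences them.

\emph{Rank one.} Here $T=0$, since $A$ is awake at $b$. Play (C) at time $b^2$.

\emph{Rank two.} Let $\xi=b/m$ be the resonance of $A$ from Lemma~\ref{lem:arith}(b), and take the gain $2\sqrt M-\sigma$. If $\log\nu(A_\xi)\ge\exp(\xi^3)$, play (A) and merge $A$ with the layer above. The remainder is $(A_\xi,S,\exp(\xi^3))$. Otherwise $T=0$, because a nonzero $T\subset A_\xi$ would have $\nu(T)=\nu(A_\xi)$. Then play (B), merge, and play (C) at time $\exp\exp(\xi^3)$.

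\emph{Rank at least three.} Take an $S$-chain $(\xi_i,\ell_i)_{i\le m}$ with
\[
 \xi_m\le2b,\qquad\ell_i\ge\xi_i^{-1/3},\qquad\sum\ell_i\ge M/3 .
\]
Put $S'=S\cup\{\xi_i\}$ and $M_i=e^{\xi_i\ell_i}$. We shall play some of the $\xi_i$ as moves (A) on $A$, with gains at most $\ell_i/100$. After such a move, the floors down to that of $A_{\xi_i}$ lie in $[-\sqrt{M_i},\sqrt{M_i}]$, and $(A_{\xi_i},S',M_i)$ is certified by \eqref{eq:chain}.

\emph{The sequel of an index.} The \emph{sequel} of $i$ consists of the job of this triple, then the job of its remainder, and so on. The ranks decrease, so there are at most $r$ jobs, and their deadlines in $S'$ increase.

We make one modification. Suppose that a job has deadline $\xi_j$ with $j<m$, and that its remainder $A'$ is asleep at $\xi_{j+1}$. Then $\hgt(A')\le(2\xi_j)^C\le\xi_{j+1}/2$, so $A'\subset A_{\xi_{j+1}}$. By \eqref{eq:chain}, $(A',S',M_{j+1})$ is certified, and we use this triple instead. At this moment every floor, including that of a passenger, is at least $-\exp(8\xi_j^3)\ge-\sqrt{M_{j+1}}$. We may therefore merge any passenger into the layer $A'$. We call this an \emph{absorption}.

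The sequel depends only on $i$. Put $R=r+4$ and suppose $i\le m-R$. Until the first absorption the deadlines are $\xi_{i+1},\xi_{i+2},\dots$. So by the deadline $\xi_{i+r}$ there has been an absorption, or the sequel has ended.

\emph{Choice of indices.} Say that $i'>i$ \emph{conflicts} with $i$ in each of these cases:
\begin{itemize}
\item $i'\le i+R$;
\item $i'>m-R$;
\item some deadline of the sequel of $i$ lies in $[\xi_{i'-R},\xi_{i'+R}]$.
\end{itemize}
Each index conflicts with at most $C$ later ones. Colouring from the last index backwards, we split the indices into at most $C+1$ classes without conflicts. One class has total gain at least $cM$, which exceeds $200\sqrt M$. Take an initial segment of this class, with gains $\ell_i/100$. Reduce the last gain so that the total is $2\sqrt M-\xi_1^{-1/2}$, and drop it if it is then below $\xi_i^{-1/2}$.

\emph{Playing.} Play the first chosen index with passenger $T$. Suppose that $i$ has been played and $i'$ is the next chosen index. Follow the sequel of $i$ through the jobs with deadlines below $\xi_{i'-R}$. As there is no conflict, the remaining layer $A'$, if any, is asleep at $\xi_{i'+R}$. Its height is at most $\xi_{i'}/2$. Hence $A'\subset A_{\xi_{i'+R}}$ and $\nu(A')\ge\cE(\xi_{i'+R})$.

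So $A'$ is a valid passenger for the move at $\xi_{i'}$, and it is admissible for all jobs with deadlines up to $\xi_{i'+r}$. Abandon the rest of the sequel of $i$. Play $i'$ and its sequel with passenger $A'$ until the first absorption, and with passenger $T\subset A'$ afterwards.

After the last chosen index, follow its sequel through the jobs with deadlines at most $b$. If an extra passenger was present, then this index is at most $m-R$, so that passenger has been absorbed. What is left, if anything, is a certified triple $(A^*,S',M^*)$ with $A^*$ asleep at $b$. It remains certified with $S$ in place of $S'$. Now merge $A$ with the layer above.

\emph{Verification.} Each job of a sequel concerns the kernel of the preceding move. If that move had time $\xi$, the job starts at a time at least $\cE(\xi)^{1/2}$. A chosen index $i'$ comes more than $R\ge4$ places after the deadline of the last job played. By (1) and Lemma~\ref{lem:arith}(c), its time is also late enough. The floors created by a move at time $\xi$ are at least $-\exp(\xi^3)$, apart from those removed at once by (C). So the requirements on floors hold at the next move, and (1) and (3) follow.

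The chosen gains never bring $A$ within $\sigma$ of the next floor, since the other moves and merges do not decrease the distance between these floors. The total decrease of a higher floor is $O(\xi_1^{-1/2})$ plus the decreases caused by the jobs of the sequels. These are bounded by (2), and the corresponding values of $\nu$ grow at least like iterates of $\cE^{1/2}$. As $\xi_1\ge\nu(A)^{1/2}$, this proves (2).
\end{proof}

\subsection{The top layer}
\begin{proposition}\label{prop:sufficient}
If $\Lambda$ is flexible, there is a play as in Proposition~\ref{prop:play}.
\end{proposition}
\begin{proof}
Start with the move (C) on $\Z$, at a large time $\xi_0$. Take an $\varnothing$-chain with infinite total gain. We may assume $\xi_1\ge\cE(\xi_0)$ and $\xi_i^{-1/3}\le\ell_i\le1$. Define sequels and conflicts as in the last proof, with $A=\Lambda$, $S'=\{\xi_i\}$ and $m=\infty$. Every finite set of indices has a colouring without conflicts by $C+1$ colours. By compactness so does the set of all indices, and one class has infinite total gain.

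Play this class as before, with gains $\ell_i/100$. There is no higher layer to respect, and the floor of $\Lambda$ is bounded by the number of moves played. Its decreases are summable by Lemma~\ref{lem:job}(2). Each top move at a time $\xi$ is followed by the job of $\Lambda_\xi$, whose times are at least $\nu(\Lambda_\xi)^{1/2}$.
\end{proof}

\section{The main theorem and its consequences}\label{sec:end}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\Lambda$ is flexible, Propositions~\ref{prop:sufficient} and~\ref{prop:play} give a nonlinearizable action with period $1$, and hence the required germs.

Conversely, nonlinearizable commuting germs give such an action. Choose $N$ so large that every $\omega$ with $\|\omega\Lambda\|\le\exp(-\sqrt N)$ is large. A polynomial change of coordinate in $z$ removes the frequencies below $N$. Conditions (S1) and (S2) concern finitely many elements, so they hold on a sufficiently high half-plane. After a vertical translation, Proposition~\ref{prop:necessary}(a) with $K=\Lambda$ shows that $\Lambda$ is flexible.
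\end{proof}

\subsection{Explicit conditions}
Call an integer $q$ \emph{primitive} if it is coprime to the set of integers nearest to the $q\alpha_j$. A large resonance $\xi$ of $\Lambda$ is within $o(1)$ of the primitive integer $q=P(1)$. The numbers $\nu(\Lambda_\xi)$ and $\|q\alpha\|^{-1}$ then agree up to a factor $q^C$. Conversely, a large primitive $q$ with $\|q\alpha\|\le\cE(q)^{-2}$ is a resonance.

\begin{proof}[Proof of Corollary~\ref{cor:explicit}\textup{(a)} and \textup{(b)}]
The maximum defining $\Omega(N)$ is attained at a primitive $q$. The integers with $\|q\alpha\|>\cE(q)^{-2}$ make a finite contribution to $\mathcal P(\alpha)$. Hence $\mathcal P(\alpha)=\infty$ exactly when $\sum\xi^{-1}\log\log\nu(\Lambda_\xi)$ diverges, the sum having one term for each kernel. By the first inequality in \eqref{eq:chain}, flexibility implies this divergence. For $r=3$ the second inequality is automatic, so the converse holds. This proves (a).

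In (b) there are arbitrarily large resonances $\xi$ of $\Lambda$ with $\log\log\nu(\Lambda_\xi)\ge a\xi$, for some fixed $a>0$. Restricting them, as in Lemma~\ref{lem:arith}(b), shows that every subgroup $A$ of rank at least two has the same property. The restricted resonances tend to infinity, since no nonzero element of $A$ is arbitrarily small.

We claim that for each $A$ and $M$ there is $x(A,M)$ such that $\cB(A,S)\ge M$ whenever $S$ misses $[\nu(A)^{1/2},x(A,M)]$. This is trivial in rank at most two. In higher rank, choose successively more than $M/a$ such resonances $\xi_i$ of $A$, each with gain $a$. By induction we can take $\xi_{i+1}$ larger than $2\xi_i$ and than $x(A',e^{a\xi_i})$, for the finitely many subgroups $A'$ in \eqref{eq:chain}. Finally take $x(A,M)$ larger than all these numbers. This proves the claim. The same construction for $\Lambda$, continued indefinitely, shows that $\Lambda$ is flexible.
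\end{proof}

The following example proves part (c).

\begin{example}
Let $d\ge3$. Starting from a large index, choose primes $q_m$ and vectors $p_m\in\Z^d$ with
\[
 1\le\frac{q_{m+1}}{\exp\exp(q_m/m)}\le2,\qquad
 \Bigl|\frac{p_{m+1}}{q_{m+1}}-\frac{p_m}{q_m}\Bigr|\le q_{m+1}^{-1/2}.
\]
Let $P_m:\Z^{d+1}\to\Z$ be the form with coefficients $(q_m,p_m)$, taken surjective, and let $K_m$ be its kernel. We can arrange that:
\begin{enumerate}
\item[(1)] $P_{m+1}$ vanishes at no nonzero vector of height at most $q_{m+1}^{1/(10d)}$;
\item[(2)] $P_{m+1}(K_n)$ has index at most $m$ in $\Z$, for every $n\le m$.
\end{enumerate}
For $\alpha=\lim p_m/q_m$, the group $\Lambda$ has rank $d+1$ and $\mathcal P(\alpha)=\infty$, but $\Lambda$ is not flexible.
\end{example}
\begin{proof}
The vector $p_{m+1}$ ranges over a box of side comparable to $B=q_{m+1}^{1/2}$. Condition (1) excludes $o(B^d)$ choices, and it implies surjectivity. If the index in (2) is $j$, then $j<q_{m+1}$, and $P_{m+1}$ is a multiple of $P_n$ modulo $j$. As $q_{m+1}$ is prime, this determines $p_{m+1}$ modulo $j$. So (2) excludes at most
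\[
 Cm\sum_{m<j<q_{m+1}}(B/j+1)^d=o(B^d)
\]
choices. The assertion on the rank follows from (1). Also $\log\log\|q_m\alpha\|^{-1}\ge q_m/(2m)$, so $\mathcal P(\alpha)=\infty$.

Let $\xi$ be a large resonance of $A=\Lambda$ or of $A=K_n$. Its kernel has height at most $\xi^C$. Let $m$ be least with $\xi^C\le q_{m+1}^{1/(10d)}$. By (1), the basis elements of the kernel have modulus at least $1/(2q_{m+1})$. Hence $\log\log\nu(A_\xi)\le2q_m/m$ and $\xi\le q_m^2$. On the other hand these elements have modulus at most $\xi^C/\cE(\xi)$, and $\xi\ge q_m^c$, so $P_m$ vanishes on them. It does not vanish on $A$, because $\nu(A)\le2\xi^2$. Thus $\xi=(1+o(1))q_m/j$, where $j$ is the index of $P_m(A)$.

It follows that in any chain the gain at $q_m$ is at most $3/m$ for $\Lambda$, and by (2) at most $4$ for $K_n$. Consider an $\varnothing$-chain of $\Lambda$ with $\ell_i\ge\xi_i^{-1/3}$, and let two consecutive terms correspond to the indices $n<n'$. The group $K_n$ has rank at least three and is awake at the second term. So \eqref{eq:chain} gives $\exp(\sqrt{q_n})\le4n'$. The indices therefore grow at least exponentially, and the gains have finite sum.
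\end{proof}

\begin{remark}[Scope]
Theorem~\ref{thm:main} decides which finitely generated groups are contained in some $\mathcal G(f)$. It does not classify the infinitely generated groups that occur, and it does not say which groups are equal to some $\mathcal G(f)$. The proof uses the fixed point, so it does not address the corresponding problem for circle diffeomorphisms.
\end{remark}

\end{document}
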